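# The sharp rank threshold of the Burer–Monteiro method for a random cost matrix

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the Max-Cut semidefinite program with an $n\times n$ Gaussian cost matrix. We prove that its solution has rank $(c_*+o(1))n^{2/5}$, where $c_*=\frac52\left(\frac4{15\pi}\right)^{2/5}\approx0.932$. We also prove that the Burer–Monteiro factorization has no spurious second-order critical point once its rank exceeds $(1+\varepsilon)c_*n^{2/5}$. So for a typical cost, the method works polynomially below the Barvinok–Pataki bound, at asymptotically the first rank that can represent the solution.

## 1. Introduction

For a symmetric $n\times n$ matrix $W$, let
$$\mathrm{SDP}(W)=\max\{\langle W,X\rangle: X\succeq0,\ X_{ii}=1\text{ for all }i\}.$$
The Burer–Monteiro method [5] maximizes $\langle W,YY^\top\rangle$ over $Y\in\mathbb R^{n\times p}$ with unit rows $Y_i$. Put
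$$S(Y)=\mathrm{Diag}(d)-W,\qquad d_i=(WYY^\top)_{ii}.$$
Call $Y$ **$\zeta$-critical** if $\|S(Y)Y\|_F\le\zeta$ and $\langle U,S(Y)U\rangle\ge-\zeta\|U\|_F^2$ for every tangent $U$, meaning $\langle U_i,Y_i\rangle=0$ for all $i$. The $0$-critical points are the second-order critical points. The landscape is **benign** if they all attain $\mathrm{SDP}(W)$.

### Previous results

* **Worst-case costs.** The landscape is benign for $p>n/2$ [4]. O'Carroll, Srinivas and Vijayaraghavan [15] constructed spurious local optima for all $2\le p\le n/2$. They left open when such optima should be expected.
* **Generic costs.** The landscape is benign for almost every $W$ above the Barvinok–Pataki bound $p\approx\sqrt{2n}$ [4]. Smoothed polynomial-time guarantees hold at this order [6]. Waldspurger and Waters [20] showed that, essentially as soon as $p$ is below the bound, a set of costs of positive measure is bad.
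* **Smaller rank.** Second-order critical points are within $O(n\|W\|/p)$ of optimal [13]. Exact guarantees need special structure, such as a rank-one solution with a well-conditioned dual certificate [2, 11, 16]. Explaining the method's success between the solution rank and $\sqrt{2n}$ is posed as an open problem in [19, §6.4].
* **Random costs.** For Gaussian $W$, $\mathrm{SDP}(W)=2n+o(n)$ [14]. Hastings [9] and Aspelmeier and Moore [1] predicted, by non-rigorous arguments about vector spin glasses, that the solution has rank of order $n^{2/5}$. For Max-Cut on $G(n,\frac12)$, Bhardwaj and Narayanan [21] recently proved a lower bound of order $(n/\log^3n)^{1/7}$. To my knowledge, no upper bound $o(\sqrt n)$ was known for Gaussian costs, either for the solution rank or for the benign threshold.

### New results

A GOE matrix has independent centered Gaussian entries up to symmetry, with variance $1/n$ off the diagonal and $2/n$ on it. An event holds **with overwhelming probability** (w.o.p.) if it fails with probability $O(n^{-D})$ for every $D$. Set
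$$\theta=(15\pi/4)^{2/5},\qquad c_*=5/(2\theta).$$

**Theorem 1.** *Fix $\varepsilon\in(0,1)$ and let $W$ be GOE. The following hold w.o.p.*

**(a)** *Every maximizer $X^*$ has rank between $(1-\varepsilon)c_*n^{2/5}$ and $(1+\varepsilon)c_*n^{2/5}$. If $p\le(1-\varepsilon)c_*n^{2/5}$, every feasible $Y$ falls short of $\mathrm{SDP}(W)$ by $\Omega_\varepsilon(n^{3/5})$.*

**(b)** *For every $p$ with $(1+\varepsilon)c_*n^{2/5}\le p\le n$, the landscape is benign. More strongly, for all $\zeta\ge0$, every $\zeta$-critical $Y$ satisfies*
$$\mathrm{SDP}(W)-\langle W,YY^\top\rangle\le n^5\zeta .$$

**(c)** *$\mathrm{SDP}(W)=2n-(\frac57\theta+o(1))n^{3/5}$. Let $X^\circ=n(W-\lambda I)_+$, with $\lambda$ chosen so that $\operatorname{tr}X^\circ=n$. Then $\|X^*-X^\circ\|_F\le n^{-c}\|X^\circ\|_F$ for an absolute $c>0$.*

The direction of a GOE matrix is uniform, so the theorem covers all but a superpolynomially small fraction of the sphere of cost matrices. Riemannian trust-region methods find a $\zeta$-critical point in $\mathrm{poly}(n,1/\zeta)$ iterations [3]. By (b), they therefore solve the SDP to any accuracy from any starting point, with iterates of size $O(n^{7/5})$. The proof uses Gaussianity, and I make no claim for other entry distributions.

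We also obtain a deterministic criterion that applies to solutions of any rank. By strong duality there is a matrix $S^*=\mathrm{Diag}(d^*)-W\succeq0$ with $S^*X^*=0$ for every maximizer $X^*$. Let $s_1\le\dots\le s_n$ be its eigenvalues, and let $\Delta=\lambda_{\max}(W)-\lambda_{\min}(W)$.

**Theorem 2.** *For any symmetric $W$ and $2\le p\le n$, the landscape is benign if $s_1+\dots+s_{p-1}>2\Delta$.*

### Plan of the proof

Near the optimum, the $n$ diagonal constraints act on $Q=X/n$ like one trace constraint together with a penalty $\frac12\|Q\|_F^2$. The penalized problem is solved by thresholding the spectrum of $W$ (§§3–5).

An approximate solution does not bound the exact rank from above, so §6 controls the small eigenvalues of $S^*$. In §7, a Hessian test with the optimal constant shows that every critical point is close to the optimum. A contraction argument then makes the gap exactly zero.

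**Notation.** We identify vectors with diagonal matrices, and scalars with constant vectors. Thus $\langle\delta,Z\rangle=\sum_i\delta_iZ_{ii}$, and $1_J$ is the projector onto the coordinates in $J$. For $\delta\in\mathbb R^n$, write $\bar\delta$ for its mean and
$$|\delta|=\|\delta\|_2/\sqrt n .$$
The symbols $\|\cdot\|$, $\|\cdot\|_*$ and $\circ$ denote the operator (or Euclidean) norm, the nuclear norm and the entrywise product.

## 2. A deterministic inequality

Let $Y$ be $\zeta$-critical. Write $S=S(Y)$, $X=YY^\top$, $Q=X/n$ and $Q^*=X^*/n$. The normalized gap is
$$g=\langle W,Q^*-Q\rangle=\langle S^*,Q\rangle=-\langle S,Q^*\rangle .$$
Let $q_1\ge\dots\ge q_p$ be the eigenvalues of $Y^\top Y/n$. Given $2\le k\le p$, let $z_1,\dots,z_k$ be orthonormal eigenvectors for the last $k$ of them. Put
$$\Pi=\sum_\alpha z_\alpha z_\alpha^\top,\qquad a_i=\|\Pi Y_i\|^2\le1,\qquad q=q_{p-k+1}.$$
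Then $\bar a\le kq$ and $q\le1/(p-k+1)$.

The next lemma refines the averaging over tangent directions used in [13].

**Lemma 3.** *For every $Z\succeq0$,*
$$-(k-1)\langle S+\zeta,Z\rangle\le\big((\Delta+\zeta)\sqrt{n\bar a}+\zeta\big)\Big(\sum_ia_iZ_{ii}^2\Big)^{1/2}.$$

*Proof.* Put $\omega_i=d_i-\lambda_{\min}(W)+\zeta$, so that $S+\zeta\preceq\omega$. A tangent matrix supported on row $i$ shows that $\omega_i\ge S_{ii}+\zeta\ge0$.

For $v\in\mathbb R^n$, define tangent matrices $U^\alpha=vz_\alpha^\top+N^\alpha$ by
$$U^\alpha_i=\frac{kv_i}{k-a_i}\big(z_\alpha-\langle z_\alpha,Y_i\rangle Y_i\big).$$
Direct calculation gives $\sum_\alpha\langle N_i^\alpha,z_\alpha\rangle=0$ and $\sum_\alpha\|N_i^\alpha\|^2=ka_iv_i^2/(k-a_i)$. When we sum the second-order condition over $\alpha$, the cross terms therefore vanish, and
$$0\le k\,v^\top(S+\zeta)v+\frac{k}{k-1}\sum_i\omega_ia_iv_i^2 .$$
By linearity, $-(k-1)\langle S+\zeta,Z\rangle\le\sum_i\omega_ia_iZ_{ii}$. Now apply Cauchy–Schwarz, using
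$$\Big(\sum_i\omega_i^2a_i\Big)^{1/2}=\|(W-\lambda_{\min}(W)+\zeta)Y\Pi+SY\Pi\|_F\le(\Delta+\zeta)\sqrt{n\bar a}+\zeta.\qquad\square$$

Taking $Z=Q^*$ bounds $g$ from above. The trace inequality $\langle S^*,Q\rangle\ge\sum_{j\le p}s_jq_j$ bounds it from below. Together they give
$$q\,(s_1+\dots+s_{p-k+1})\le g\le2(\Delta+\zeta)q+2\zeta.\tag{1}$$

*Proof of Theorem 2.* With $k=2$ and $\zeta=0$, (1) forces $q=0$, and hence $g=0$. $\square$

## 3. The random setting

From now on $W$ is GOE and $n$ is large. All statements hold w.o.p., simultaneously for all objects quantified in them. We use the following conventions.

* $x\lesssim y$ means $x\le Cy$, and $x\prec y$ means $|x|\le(\log n)^Cy$.
* $x=y\pm z$ means $|x-y|\le z$.
* $\eta$ denotes $n^{-c}$, where $c>0$ may change between occurrences. It absorbs constants and logarithms.

Constants may depend on fixed parameters and on the implicit constants in hypotheses.

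### Standard tools

1. **Rigidity** [7]. For each fixed $c>0$, w.o.p. every eigenvalue $\lambda_j(W)$ is within $n^{c-2/3}\min(j,n+1-j)^{-1/3}$ of the corresponding quantile of the semicircle law.
2. **Concentration** [12]. A $1$-Lipschitz function on the unit sphere, or on $SO(n)$ with the Frobenius metric, deviates from its mean by $s$ with probability at most $2e^{-cns^2}$.
3. **Sample covariances** [10]. For independent $x_1,\dots,x_j\sim N(0,G)$,
$$\mathbb E\Big\|\sum_i(x_ix_i^\top-G)\Big\|\lesssim\sqrt{j\|G\|\operatorname{tr}G}+\operatorname{tr}G.$$
4. **Gaussian inequalities** [18]. A set of Gaussian width $w$ has an $s$-net of size $\exp(O(w^2/s^2))$ (Sudakov). A matrix $\Gamma$ with i.i.d. standard Gaussian entries has $\mathbb E\|G^{1/2}\Gamma G^{1/2}\|\lesssim\sqrt{\|G\|\operatorname{tr}G}$ (Chevet). A standard Gaussian vector has $x^\top Bx-\operatorname{tr}B\prec\|B\|_F$ w.o.p. (Hanson–Wright).

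We also use Schur's inequality $\|A\circ X\|\le\|A\|$ for feasible $X$. For positive semidefinite $A,B$ of equal trace,
$$\|A^{1/2}-B^{1/2}\|_F^2\le\|A-B\|_*\le2\sqrt{\operatorname{rank}B}\,\|A-B\|_F.\tag{2}$$
The first inequality is due to Powers and Størmer [17]. The second holds because $A-B$ is traceless and has at most $\operatorname{rank}B$ negative eigenvalues.

### Spectral scales

Put
$$\tau=n^{-2/5},\qquad L=2+\tau-W,\qquad\mu=n^{-\beta},$$
where $\beta\in(0,1/100]$ is fixed. We take $\beta=1/100$ except in Proposition 9.

Let $P$ be the spectral projector of $L$ on $[0,\mu]$. Let $P_1$ be the projector on its lowest $m_1=\lfloor\sqrt n\rfloor$ eigenvectors. Set
$$R=(I-P)L^{-1},\qquad\rho=\operatorname{tr}R/(n-m_1).$$
The semicircle law $\nu$ has density $(1+O(x))\sqrt x/\pi$ at $2-x$, and $\int(2-y)^{-1}d\nu(y)=1$. Rigidity therefore gives $P_1\preceq P$ and
$$\tau/2\preceq L\preceq4.5,\qquad\operatorname{rank}P\lesssim n\mu^{3/2},\qquad\operatorname{tr}(PL^{-1})\lesssim n\sqrt\mu,\qquad\rho=1\pm\eta.$$

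For a matrix $V$ with $n$ rows, define its edge part $V_e=PV$ and bulk part $V_b=(I-P)V$. Write $\|V\|_L^2=\langle V,LV\rangle$. For $Z=VV^\top$, write $Z_e=PZP$. Then
$$\|V_b\|_F^2\le\mu^{-1}\|V\|_L^2,\qquad\|(I-P_1)V\|_F^2\lesssim n^{1/3}\|V\|_L^2.\tag{3}$$

### The penalized problem

Choose $t$ so that $Q^\circ=(t-L)_+=X^\circ/n$ has trace one. Define
$$r=\operatorname{rank}Q^\circ,\qquad f(Z)=\langle L,Z\rangle+\tfrac12\|Z\|_F^2,\qquad f^\circ=f(Q^\circ)=t-\tfrac12\|Q^\circ\|_F^2.$$
By rigidity, the trace condition reads $\frac{4n}{15\pi}(t-\tau)^{5/2}=1+o(1)$. Hence $t=(1+\theta+o(1))\tau$. Integrating against the same density gives
$$r=(c_*+o(1))n^{2/5},\qquad\|Q^\circ\|_F^2=(\tfrac47\theta+o(1))\tau,\qquad f^\circ=(1+\tfrac57\theta+o(1))\tau.\tag{4}$$
For fixed $x>0$, the eigenvalue of $L$ of index $\lfloor xr\rfloor$, counted from the bottom, is
$$t+\big(\theta(x^{2/3}-1)+o(1)\big)\tau.\tag{5}$$
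Since $L+Q^\circ=t+(L-t)_+$, every $Z\succeq0$ satisfies
$$f(Z)\ge f^\circ+\tfrac12\|Z-Q^\circ\|_F^2+t(\operatorname{tr}Z-1).\tag{6}$$
Finally, define a mean-zero vector $\delta^\circ$ and a set $\mathcal K$ by
$$\delta^\circ_i=\tfrac12(1-X^\circ_{ii}),\qquad\mathcal K=\{Z=PZP\succeq0:\langle L,Z\rangle\le\tau\log n\}.$$

## 4. Uniform eigenvector estimates

Condition on the eigenvalues and write $L=O\Lambda O^\top$, with $O$ Haar distributed on $SO(n)$. The matrix $G=O^\top PL^{-1}O$ is deterministic and diagonal, with $\|G\|\lesssim1/\tau$ and $\operatorname{tr}G\lesssim n\sqrt\mu$.

Concentration of the distance to a set, with a union bound, gives the following principle.

> **Enlargement.** Let $\mathcal A_1,\dots,\mathcal A_N\subset SO(n)$ each have measure at least $1/2$. Then w.o.p. each $\mathcal A_j$ contains a point $O_j$ with $\|O-O_j\|_F\prec\sqrt{(1+\log N)/n}$.

**Lemma 4.** *For all $\delta\in\mathbb R^n$ and all symmetric $B=PBP$,*
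$$\langle\delta-\bar\delta,B\rangle\prec|\delta|\,\|B\|_F+\big(\mu^{1/2}\|\delta\|_\infty+\mu^{1/4}\tau^{-1/2}|\delta|\big)\|L^{1/2}BL^{1/2}\|_*.$$

*Proof.* First let $\delta=1_J$ with $\#J=j$, and put $H=1_J-j/n$. The projector $O^\top1_JO$ has the law of the projector onto the row space of a $j\times n$ standard Gaussian matrix $\Gamma$. That projector is the conditional expectation of $\Gamma^\top\Gamma/n$ given the row space. Jensen's inequality and tool 3 give
$$\mathbb E\|G^{1/2}O^\top HOG^{1/2}\|\lesssim\mu^{1/2}+\mu^{1/4}\sqrt{j/(n\tau)}.$$
Let $\mathcal A_J$ be the set of rotations for which this norm is at most twice its mean. There are at most $n^j$ sets $J$ of size $j$. Enlargement gives $O_J\in\mathcal A_J$ with $\|O^\top HO-O_J^\top HO_J\|_F\prec\sqrt{j/n}$. Pairing with $O^\top BO$ proves the lemma for all indicator vectors.

In general, write $\delta=\int_0^{\|\delta\|_\infty}(1_{\{\delta>s\}}-1_{\{\delta<-s\}})\,ds$. Each of these level sets has $\sqrt{j/n}\le\min(1,|\delta|/s)$. The integral of this bound is $\prec|\delta|$, because $\|\delta\|_\infty\le\sqrt n|\delta|$. $\square$

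We record a consequence. If $Z\succeq0$, $\langle L,Z\rangle\lesssim\tau$, $\|Z\|_F\lesssim\sqrt\tau$ and $\|h\|_\infty\lesssim1$, then
$$\langle h,Z\rangle=\bar h\operatorname{tr}Z\pm\eta.\tag{7}$$
Indeed, $\|Z-Z_e\|_*\lesssim\sqrt{\tau/\mu}$ by (3), and Lemma 4 applies to $Z_e$.

**Lemma 5.**

1. *$\|\delta^\circ\|_\infty\prec\sqrt\tau$ and $|\delta^\circ|^2=\frac12\|Q^\circ\|_F^2\pm\eta\tau$.*
2. *For each $Z\in\mathcal K$ there is a vector $u$ with $\bar u=0$, $|u|=1$, $\|u\|_\infty\prec1$ and $\langle u,Z\rangle\ge\sqrt2\|Z\|_F-\eta(\sqrt\tau+\|Z\|_F)$.*
3. *If $Z\in\mathcal K$ and $\|Z\|_F\lesssim\sqrt\tau$, then $\langle\delta^\circ,Z\rangle=-\langle Q^\circ,Z\rangle\pm\eta\tau$.*

*Proof.* **One matrix.** Fix a symmetric $b$ supported on the edge coordinates, that is, on the support of $G$. Define $\varphi_b(O)_i=n(ObO^\top)_{ii}-\operatorname{tr}b$. Call $O$ *regular for $b$* if
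$$\max_i\|(Ob)_i\|\prec\frac{\|b\|_F}{\sqrt n},\qquad\|\varphi_b(O)\|_\infty\prec\|b\|_F,\qquad|\varphi_b(O)|=(\sqrt2\pm\eta)\|b\|_F.$$
Each row of $O$ is a normalized Gaussian vector, so the first two properties hold w.o.p. by Hanson–Wright. The fourth moments of the sphere give
$$\mathbb E|\varphi_b|^2=\frac{2n}{n+2}\Big(\|b\|_F^2-\frac{(\operatorname{tr}b)^2}n\Big)=(2\pm\eta)\|b\|_F^2,$$
where we used $\operatorname{rank}b\le\eta n$.

If $O$ and $O'$ both have the first property, the identity $(ObO^\top-O'bO'^\top)_{ii}=\langle O_i-O_i',b(O_i+O_i')\rangle$ yields
$$|\varphi_b(O)-\varphi_b(O')|\prec\|b\|_F\|O-O'\|_F.\tag{8}$$
So $|\varphi_b|$ agrees w.o.p. with a function on $SO(n)$ whose Lipschitz constant is $\prec\|b\|_F$. Both functions are bounded by $n^C\|b\|_F$. Concentration now gives the third property, so $O$ is regular for $b$ w.o.p.

For $b^\circ=O^\top Q^\circ O=(t-\Lambda)_+$ we have $\delta^\circ=-\frac12\varphi_{b^\circ}(O)$. This proves part 1.

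**All matrices.** By Chevet's inequality, the deterministic set $O^\top\mathcal KO$ has Gaussian width $\prec\sqrt{n\tau}\,\mu^{1/4}$. By Sudakov's inequality, it contains a $\mu^{1/8}\sqrt\tau$-net of nonzero matrices whose log-cardinality is $\prec n\mu^{1/4}$.

For each net point $b$, enlargement gives a rotation $O_b$ that is regular for $b$, $b^\circ$ and $b+b^\circ$, with $\|O-O_b\|_F\prec\mu^{1/8}$.

Given $Z\in\mathcal K$, let $b$ be a net point nearest to $O^\top ZO$. Apply Lemma 4 to $Z-ObO^\top$, and use $\|ObO^\top-O_bbO_b^\top\|_*\le2\|O-O_b\|_F\|b\|_F$. For every mean-zero $u$ with $\|u\|_\infty\prec1$, this gives
$$\langle u,Z\rangle=\tfrac1n\,u\cdot\varphi_b(O_b)\pm\eta(\sqrt\tau+\|Z\|_F).$$
For part 2, take $u=\varphi_b(O_b)/|\varphi_b(O_b)|$.

For part 3, take $u=\delta^\circ/\sqrt\tau$. By (8), $|\delta^\circ+\frac12\varphi_{b^\circ}(O_b)|\le\eta\sqrt\tau$. By polarization, $\frac1n\varphi_{b^\circ}(O_b)\cdot\varphi_b(O_b)=2\langle b^\circ,b\rangle\pm\eta\tau$. Finally, $\langle b^\circ,b\rangle=\langle Q^\circ,Z\rangle\pm\eta\tau$. $\square$

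**Lemma 6.** *Write $R=\rho(I-P_1)+\tilde R$.*

1. *For any polynomially many pairs $x,y$ determined by the eigenvalues and the lowest $m_1$ eigenvectors, $x^\top\tilde Ry\prec\|x\|\|y\|/(\mu\sqrt n)$. Also $(P_1)_{ij}\prec n^{-1/2}$ and $(R-\rho)_{ij}\prec1/(\mu\sqrt n)$ for all $i,j$.*
2. *Suppose $\bar\delta=0$ and $\|\delta\|_\infty\prec\sqrt\tau$. Then $\|P_1\delta P_1\|_F\prec\sqrt\tau$, and for all $Z\in\mathcal K$,*
$$\langle\delta R\delta,Z\rangle=|\delta|^2\operatorname{tr}Z\pm\eta(\tau+\sqrt\tau\|Z\|_F).$$
3. *If $\#J\le n^{4/5}$ and $PV=0$, then $\|1_JV\|_F\le(1+\eta)\|V\|_L$.*
4. *$\|x\|_4\lesssim n^{-1/4}\|x\|_2$ for all $x$ in the range of $P_1$.*

*Proof.* **1.** Given the stated data, $R$ is uniformly rotated within the range of $I-P_1$. Its quadratic form at a unit vector of that space has mean $\rho$ and Lipschitz constant $2/\mu$. Apply concentration and polarize. Hanson–Wright gives $(P_1)_{ii}\prec m_1/n$, and the entrywise bounds follow.

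**2.** Fix a mean-zero $\delta$ with $\|\delta\|_\infty\le1$. As functions of $O$,
$$\Phi_1=\|P_1\delta P_1\|_F\quad\text{and}\quad\Phi_2=\|P_1(\delta R\delta-\rho|\delta|^2)P_1\|_F$$
have Lipschitz constants $O(1)$ and $O(1/\mu)$.

If $H$ is traceless and $\|H\|\le1$, the entries of $O^\top HO$ have second moment $O(1/n)$. Thus $\mathbb E\|P_1HP_1\|_F\lesssim m_1/\sqrt n\le1$, and in particular $\mathbb E\Phi_1\lesssim1$. Also
$$\Phi_2\le\rho\|P_1(\delta^2-|\delta|^2)P_1\|_F+\rho\Phi_1+\|P_1\delta\tilde R\delta P_1\|_F,$$
so $\mathbb E\Phi_2\prec1/\mu$ by part 1.

The admissible $\delta$ have an $n^{-2}$-net in the sup norm of size $e^{O(n\log n)}$. Concentration therefore gives $\Phi_1\prec1$ and $\Phi_2\prec1/\mu$ for all of them at once.

Rescaling gives the claim with $P_1ZP_1$ in place of $Z$. To pass to $Z$, note that $\|Z-P_1ZP_1\|_*\prec n^{-1/30}$ by (3), while $\|\delta R\delta\|\prec\tau/\mu$.

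**3.** Take $\frac14$-nets of the unit spheres of all coordinate subspaces of dimension at most $n^{4/5}$. They have $e^{O(n^{4/5}\log n)}$ points in total. Concentration of $x^\top Rx$ gives $\|1_J(R-\operatorname{tr}R/n)1_J\|\prec n^{-1/10}/\mu$. Hence $\|1_JR^{1/2}\|\le1+\eta$. Now use $V=R^{1/2}L^{1/2}V$.

**4.** On the sphere, $\|x\|_4$ is $1$-Lipschitz with mean $O(n^{-1/4})$. Apply concentration to a $\frac12$-net, of size $5^{m_1}$, of the unit sphere of the range of $P_1$. $\square$

## 5. The optimal value and the primal solution

Let $Z=VV^\top$ with $\langle L,Z\rangle\le\tau\log n$. Let $\bar\delta=0$ and $\|\delta\|_\infty\prec\sqrt\tau$. Completing the square in $V_b$ gives the exact identity
$$\langle L-\delta,Z\rangle=\langle L-\delta-\delta R\delta,Z_e\rangle+\|V_b-R\delta V_e\|_L^2-\langle V_b,\delta V_b\rangle.$$
The last term is $\prec\tau^{3/2}/\mu$. By Lemma 6(2),
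$$\langle L-\delta,Z\rangle=\langle L-\delta-|\delta|^2,Z_e\rangle+\|V_b-R\delta V_e\|_L^2\pm\eta(\tau+\sqrt\tau\|Z_e\|_F).\tag{9}$$
Suppose also that $\|Z_e\|_F\lesssim\sqrt\tau$, and take $\delta=\delta^\circ$. Lemma 5 and the identity $L+Q^\circ-t=(L-t)_+$ give
$$\langle L-\delta^\circ-f^\circ,Z\rangle=\langle(L-t)_+,Z_e\rangle+\|V'\|_L^2\pm\eta\tau,\qquad V':=V_b-R\delta^\circ V_e.\tag{10}$$

**Proposition 7.**

1. *$\langle L,Q^*\rangle=f^\circ\pm\eta\tau$.*
2. *If $nQ$ is feasible and $\langle L,Q\rangle\lesssim\tau$, then $\|Q\|_F\lesssim\sqrt\tau$ and*
$$\langle L,Q\rangle\ge f^\circ+\tfrac12\|Q-Q^\circ\|_F^2-\eta\tau.$$
3. *$S^*=L-\delta^\circ-f^\circ-\xi$ for a vector $\xi$ with $|\xi|\le\eta\sqrt\tau$ and $\bar\xi=\pm\eta\tau$.*

*Proof.* **Upper bound in 1.** Put $Y^\circ=(X^\circ)^{1/2}$ and $\tilde Y=Y^\circ+R\delta^\circ Y^\circ$. Lemmas 5(1) and 6(2) give $\|\tilde Y\|_L^2/n=f^\circ\pm\eta\tau$. We show that $\tilde Y$ is close to a matrix with unit rows.

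The matrix
$$\hat Y=(1+\rho\delta^\circ)Y^\circ+\tilde R\delta^\circ Y^\circ$$
differs from $\tilde Y$ by $\rho P_1\delta^\circ P_1Y^\circ$. This has Frobenius norm $\prec\tau\sqrt n$, since $\|Y^\circ\|\lesssim\sqrt{n\tau}$.

The columns of $X^\circ$ have norm $\lesssim\sqrt{n\tau}$, and $\|\delta^\circ Y^\circ\|_F^2\prec n\tau$. So Lemma 6(1) gives $(\tilde R\delta^\circ X^\circ)_{ii}\prec\tau/\mu$ and $\|(\tilde R\delta^\circ Y^\circ)_i\|^2\prec\tau/\mu^2$. Consequently
$$\|\hat Y_i\|^2=(1+\rho\delta_i^\circ)^2(1-2\delta_i^\circ)\pm\eta\sqrt\tau=1\pm\eta\sqrt\tau.$$
Normalizing the rows of $\hat Y$ gives a feasible factor within Frobenius distance $\eta\sqrt{n\tau}$ of $\tilde Y$. Thus $\langle L,Q^*\rangle\le f^\circ+\eta\tau$.

**Part 2.** Take $u$ from Lemma 5(2) for $Q_e$, and apply (9) with $\delta=-\sigma u$, where $0\le\sigma\lesssim\sqrt\tau$. Feasibility gives $\langle\delta,Q\rangle=0$, so
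$$\langle L,Q\rangle\ge\langle L,Q_e\rangle+\sqrt2\,\sigma\|Q_e\|_F-\sigma^2-\eta(\tau+\sqrt\tau\|Q_e\|_F).$$
The choice $\sigma=\sqrt\tau$ shows that $\|Q_e\|_F\lesssim\sqrt\tau$. The choice $\sigma=\|Q_e\|_F/\sqrt2$ then gives $\langle L,Q\rangle\ge f(Q_e)-\eta\tau$.

Let $V=Q^{1/2}$. By (3), $\operatorname{tr}Q_e=1\pm\eta$. Since $\|V_e\|\lesssim\tau^{1/4}$, we also have
$$\|Q-Q_e\|_F\le2\|V_e\|\|V_b\|_F+\|V_b\|_F^2\le\eta\sqrt\tau.$$
Now (6) proves part 2. Taking $Q=Q^*$ completes part 1 and shows that
$$\|Q^*-Q^\circ\|_F\le\eta\sqrt\tau.\tag{11}$$

**Part 3.** Write $S^*=L-\delta^*$ and $V=(Q^*)^{1/2}$. The mean of $\delta^*$ is $\langle L,Q^*\rangle$, which gives the bound on $\bar\xi$. By (10) and part 1, $\|V'\|_L^2\le\eta\tau$. From $\delta^*V=LV$ we get
$$(\delta^*-\delta^\circ)V=LV_e+LV'-\delta^\circ V_b-P\delta^\circ V_e.$$
The left side has Frobenius norm $|\delta^*-\delta^\circ|$. The first three terms on the right have norm at most $\eta\sqrt\tau$, using $\|LV_e\|_F^2\lesssim\mu\tau$ and (3).

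For the fourth term, let $T=PT$ with $\|T\|_F=1$, and let $B$ be the symmetric part of $TV_e^\top$. Then $\|B\|_F\lesssim\tau^{1/4}$ and $\|L^{1/2}BL^{1/2}\|_*\lesssim\sqrt{\mu\tau}$. Lemma 4 gives $\langle T,\delta^\circ V_e\rangle\le\eta\sqrt\tau$.

Thus $|\delta^*-\delta^\circ|\le\eta\sqrt\tau$. Since $f^\circ\lesssim\tau$, also $|\xi|\le\eta\sqrt\tau$. $\square$

Theorem 1(c) follows from part 1, (4) and (11).

By (5), every matrix of rank at most $(1-\varepsilon)c_*n^{2/5}$ is at Frobenius distance $\gtrsim\sqrt\tau$ from $Q^\circ$. Parts 1 and 2 therefore give the $\Omega_\varepsilon(n^{3/5})$ deficit and the rank lower bound in Theorem 1(a).

## 6. The dual certificate

A few entries of $\xi$ near $1$ could create many localized null vectors of $S^*$. We exclude this by a leave-one-out argument, in the spirit of the cavity method.

**Lemma 8.** *$\xi_i\le0.9$ for every $i$.*

*Proof.* Delete row and column $i$ of $W$ to get $W^-$, and let $w$ be the off-diagonal part of the deleted column. Let $YY^\top$ be an optimum for $W^-$, chosen as a function of $W^-$ alone. Let $S^-=d^--W^-$ be its dual certificate.

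The matrix $W^-$ is a rescaled GOE matrix. Proposition 7 therefore gives $\|YY^\top\|_F\lesssim n\sqrt\tau$ and $|d^--2|\lesssim\sqrt\tau$. Since $w$ is independent of $Y$,
$$\|Y^\top w\|=1+o(1),\qquad\|w\|=1+o(1),\qquad\|w\|_\infty\prec n^{-1/2}.$$

Place the unit vector $y=Y^\top w/\|Y^\top w\|$ at site $i$. Replace each $Y_j$ by the normalization $\hat Y_j$ of $Y_j+w_jy/4$. Then
$$\hat Y_j-Y_j=\tfrac14w_j\big(y-\langle y,Y_j\rangle Y_j\big)+O(w_j^2).$$
We have $\sum_jw_j^2\langle y,Y_j\rangle^2\prec\|Y\|^2/n\lesssim\sqrt\tau$. So the terms of the objective involving site $i$ contribute
$$W_{ii}+2\sum_jw_j\langle y,\hat Y_j\rangle=2+\tfrac12+o(1).$$
Because $S^-Y=0$, the remaining terms decrease by
$$\langle\hat Y-Y,S^-(\hat Y-Y)\rangle\le\frac{1+o(1)}{16}\sum_j(d_j^-+\|W^-\|)w_j^2=\tfrac14+o(1).$$
Hence $\mathrm{SDP}(W)\ge\mathrm{SDP}(W^-)+\frac94-o(1)$.

On the other hand, deleting site $i$ from $X^*$ gives $\mathrm{SDP}(W)\le\mathrm{SDP}(W^-)+2d_i^*-W_{ii}$. Thus $d_i^*\ge\frac98-o(1)$, and $\xi_i=2-d_i^*+o(1)\le\frac78+o(1)$. Take a union bound over $i$. $\square$

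**Proposition 9.**

1. *If $Z\succeq0$, $\operatorname{tr}Z\le1$, $\|Z\|\lesssim\tau$ and $\langle S^*,Z\rangle\lesssim\tau$, then $\langle L,Z\rangle\lesssim\tau$.*
2. *For each fixed $\varepsilon'>0$, we have $s_j\gtrsim\tau$ for all $j\ge(1+\varepsilon')r$.*

*Proof.* Proposition 7 gives $|\xi|\le n^{-c_0}\sqrt\tau$ for some $c_0\in(0,1/100]$. None of $Q^\circ,\delta^\circ,f^\circ,\xi$ depends on $\beta$. In this proof we use §4 and (10) with $\beta=c_0$, so that $|\xi|\le\mu\sqrt\tau$.

Let $Z=VV^\top$ satisfy $\operatorname{tr}Z\le1$ and $\|Z\|\lesssim\tau$, so $\|Z\|_F\lesssim\sqrt\tau$. Assume for now that $\langle L,Z\rangle\le\tau\log n$. We claim that
$$\langle S^*,Z\rangle\ge\langle(L-t)_+,Z_e\rangle+\tfrac1{20}\|V'\|_L^2-\eta\tau.\tag{12}$$

Put $\chi_i=\max(\xi_i,-1)\in[-1,0.9]$. Then $\xi\le\chi$, $|\chi|\le|\xi|$ and $\bar\chi\le\bar\xi+|\xi|^2\le\eta\tau$. By (10), it suffices to prove $\langle\chi,Z\rangle\le0.95\|V'\|_L^2+\eta\tau$.

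Let $J=\{i:|\chi_i|>n^{-1/10}\}$, so $\#J\le n^{4/5}$. Lemma 4 gives
$$\langle h-\bar h,Z_e\rangle\prec|h|\sqrt\tau+\sqrt\mu\,\tau\|h\|_\infty\quad\text{for every }h.$$
Applying this to $h=\chi$, $\chi^2$ and $1_{J^c}\chi^2$ yields
$$\langle\chi,Z_e\rangle\le\eta\tau,\qquad\|\chi V_e\|_F^2\le\eta\tau,\qquad\|1_{J^c}\chi V_e\|_F^2\prec\mu^2\tau.$$

It remains to bound $2\langle V_b,\chi V_e\rangle+\langle V_b,\chi V_b\rangle$. Since $\|V_b\|_F^2\prec\tau/\mu$, the rows outside $J$ contribute $\prec\sqrt\mu\,\tau+n^{-1/10}\tau/\mu$. For the rows in $J$, Lemma 6(3) gives $\|1_JV_b\|_F\prec\sqrt\tau$. Therefore
$$\langle\chi,Z\rangle\le0.9\|1_JV_b\|_F^2+\eta\tau.$$

Next, expand $R=\rho-\rho P_1+\tilde R$. Parts 1 and 2 of Lemma 6 give $\|1_JR\delta^\circ P_1\|_F\prec\sqrt\tau\,n^{3/20}/\mu$. Using $\|V\|\lesssim n^{-1/5}$ and (3),
$$\|1_JR\delta^\circ V_e\|_F\le\|1_JR\delta^\circ P_1\|_F\|V\|+\|R\delta^\circ\|\,\|(P-P_1)V\|_F\prec\frac{\sqrt\tau}{\mu}\big(n^{-1/20}+n^{-1/30}\big).$$
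Lemma 6(3), applied to $V'$, now gives $\|1_JV_b\|_F\le(1+\eta)\|V'\|_L+\eta\sqrt\tau$. This proves (12).

**Part 1.** By (12) and Lemma 6(2),
$$\langle L,Z\rangle\le\langle(L-t)_+,Z_e\rangle+t+2\|V'\|_L^2+2\langle\delta^\circ R\delta^\circ,Z_e\rangle\lesssim\langle S^*,Z\rangle+\tau.$$
If some $Z$ as in part 1 had $\langle L,Z\rangle>\tau\log n$, scaling it down to equality would contradict this bound. So the temporary assumption holds automatically, and part 1 follows.

**Part 2.** Let $j=\lceil(1+\varepsilon')r\rceil$. We may assume $s_j\le\tau$. Let $Z$ be $1/j$ times the projector on the lowest $j$ eigenvectors of $S^*$. Part 1 applies, so $\operatorname{tr}Z_e\ge1-\eta$.

Since $\|Z_e\|\le1/j$, a constant fraction of this trace lies outside the lowest $(1+\varepsilon'/2)r$ eigenvectors of $L$. There $L-t\gtrsim\tau$ by (5). Now (12) gives $s_j\ge\langle S^*,Z\rangle\gtrsim\tau$. $\square$

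Since $S^*X^*=0$, part 2 gives the rank upper bound. This completes Theorem 1(a).

## 7. The landscape

We prove Theorem 1(b) in the notation of §2. Let $p\ge(1+\varepsilon)c_*n^{2/5}$. Suppose, for a contradiction, that a $\zeta$-critical point has $g>n^4\zeta$.

Since $g\le5$, we have $\zeta\le5n^{-4}$. Then (1) with $k=2$ gives $g\lesssim\tau$. Write $S=L-\delta$. Proposition 7 gives
$$\langle L,Q\rangle\lesssim\tau,\qquad\|Q\|_F\lesssim\sqrt\tau,\qquad g\ge\tfrac12\|Q-Q^\circ\|_F^2-\eta\tau.\tag{13}$$
Also $|\delta|=\|\delta Y\|_F/\sqrt n\le(\|LY\|_F+\zeta)/\sqrt n\lesssim\sqrt\tau$.

### 7.1 A sharp Hessian test

Lemma 3 loses a factor $\Delta\approx4$. We remove it by using $R$ to correct the test directions.

**Lemma 10.** *Let $k\le r$. Suppose $Z=EE^\top$ satisfies $\max_iZ_{ii}\lesssim1/n$, $\langle L,Z\rangle\lesssim\tau$ and $\|Z\|_F\lesssim\sqrt\tau$. Then*
$$-k\langle S,Z\rangle\le\bar a\operatorname{tr}Z+\eta.$$

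*Proof.* For each column $v$ of $E$ and each $\alpha\le k$, put $\gamma=v\circ(Yz_\alpha)$. An unlabelled sum $\sum$ runs over all pairs $(v,\alpha)$. Let
$$\Psi=\sum\gamma\gamma^\top=Z\circ(Y\Pi Y^\top).$$
By (7), $\operatorname{tr}\Psi=\langle a,Z\rangle=\bar a\operatorname{tr}Z\pm\eta\lesssim1$.

**Step 1: $\Psi$ is spread out.** We show that for every $T\succeq0$,
$$\langle T,\Psi\rangle\lesssim n^{-1/15}\|T\|+\tau\|T\|_F.\tag{14}$$
Write $\Psi=FF^\top$, with rows $F_i=E_i\otimes\Pi Y_i$. Put $\tilde E=P_1E$ and $\tilde Y=P_1Y\Pi$. Let $\tilde F_i=\tilde E_i\otimes\tilde Y_i$ if $\|\tilde Y_i\|\le2$, and $\tilde F_i=0$ otherwise. In both cases
$$\|F_i-\tilde F_i\|\le\|E_i\|\,\|\Pi Y_i-\tilde Y_i\|+2\|E_i-\tilde E_i\|.$$
So (3) gives $\|F-\tilde F\|_F^2\lesssim n^{1/3}\tau=n^{-1/15}$.

For a symmetric $A=P_1AP_1$, apply Lemma 6(4) first to its rows and then to its eigenvectors:
$$\sum_{i,j}A_{ij}^4\lesssim n^{-1}\sum_i(A^2)_{ii}^2\lesssim n^{-2}\|A\|_F^4.$$
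By Cauchy–Schwarz,
$$\|\tilde F\tilde F^\top\|_F\le\|(\tilde E\tilde E^\top)\circ(\tilde Y\tilde Y^\top)\|_F\lesssim\|Z\|_F\|X\|_F/n\lesssim\tau.$$
Since $\Psi\preceq2(F-\tilde F)(F-\tilde F)^\top+2\tilde F\tilde F^\top$, (14) follows.

**Step 2: tangent directions.** Put $M=R\,\mathrm{Diag}(\gamma)Y$, so that $\langle M_i,Y_i\rangle=((R\circ X)\gamma)_i$. Let $J=\{i:|\delta_i|>n^{-1/20}\}$, so $\#J\lesssim n^{7/10}$. Consider
$$T_1=\big((R-\rho)\circ X\big)^2,\qquad T_2=(R1_JR)\circ X.$$
Both are positive semidefinite, with operator norm $\lesssim\mu^{-2}$ by Schur's inequality. Lemma 6(1) and (13) give $\|T_1\|_F\prec n^{3/10}\mu^{-2}$. Since $\operatorname{tr}T_2\le\mu^{-2}\#J$, we have $\|T_2\|_F\lesssim n^{7/20}\mu^{-2}$. Thus (14) and $\rho=1\pm\eta$ yield
$$\sum\|(R\circ X)\gamma-\gamma\|^2\le\eta,\qquad\sum\|1_JM\|_F^2\le\eta.\tag{15}$$

Form $N$ from $M$ in two steps. First set the rows in $J$ to zero. Then add to each row $i$ the multiple of $Y_i$ that makes $\langle N_i,Y_i\rangle=\gamma_i$. By (15), $\sum\|N-M\|_F^2\le\eta$.

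The matrices $U=vz_\alpha^\top-N$ are tangent, and $\sum\|U\|_F^2\lesssim n$. The second-order condition gives
$$0\le k\langle S,Z\rangle-2\sum\langle Sv,Nz_\alpha\rangle+\sum\langle N,(L-\delta)N\rangle+O(n\zeta).$$

**Step 3: estimating the terms.** We have $\|SE\|_F\le\|LE\|_F+\|\delta E\|_F\lesssim\sqrt\tau$. For fixed $v$, we have $\sum_\alpha Mz_\alpha=R(v\circ a)$. Hence the cross term has absolute value $\lesssim\sqrt\tau/\mu+\eta\sqrt{k\tau}$, which is at most $\eta$.

Since $RLR=R$, (15) gives
$$\sum\|M\|_L^2=\sum\gamma^\top(R\circ X)\gamma=\operatorname{tr}\Psi\pm\eta.$$
The same estimate therefore holds for $\sum\|N\|_L^2$.

In $\sum\langle N,\delta N\rangle$, the rows outside $J$ contribute $O(n^{-1/20}\mu^{-2})$. For $i\in J$ we have $N_i=\gamma_iY_i$. These rows contribute at most $\sum_i|\delta_i|Z_{ii}\lesssim\sqrt\tau$ in absolute value.

Altogether, $0\le k\langle S,Z\rangle+\operatorname{tr}\Psi+\eta$. $\square$

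### 7.2 Every critical point is close to the optimum

Take $k=\lceil r/\log n\rceil$, so $q\lesssim\tau$. We show that $q=o(\tau)$, uniformly in $Y$ and $p$. Fix $\kappa>0$ and suppose that $q\ge\kappa\tau$.

Let $P'$ be the projector on the top $p-k$ eigenvectors of $Q$. Then $P'\preceq Q/q$, so $\|SP'\|_F\le\zeta/\sqrt{nq}\le\zeta$. Put
$$E=(Q^*)^{1/2}-P'(Q^\circ)^{1/2},\qquad Z=EE^\top.$$
Then $Z\preceq2Q^*+2(t/q)Q$, so $Z$ meets the hypotheses of Lemma 10. Moreover $\langle S,Z\rangle=-g+O(\zeta)$. By (2) and (11), $\operatorname{tr}Z=\operatorname{tr}((I-P')Q^\circ)+o(1)$. Lemma 10 and $\bar a\le kq$ give
$$g\le q\operatorname{tr}((I-P')Q^\circ)+o(\tau).$$
Also $\|Q-P'Q\|_F\le\sqrt k\,q=o(\sqrt\tau)$. Combining these bounds with (13),
$$\|P'Q-Q^\circ\|_F^2-2q\operatorname{tr}((I-P')Q^\circ)\le o(\tau).\tag{16}$$

Let $H=(P'Q-qP')-Q^\circ$. Expanding shows that the left side of (16) equals
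$$\|H\|_F^2+2q\operatorname{tr}H+(p-k)q^2.$$
Since $P'Q-qP'\succeq0$, the matrix $H$ has at most $r$ negative eigenvalues. Each negative eigenvalue $x$ contributes $x^2+2qx\ge-q^2$, and the others contribute nonnegatively. The expression is therefore at least
$$(p-k-r)q^2\gtrsim\varepsilon\kappa^2\tau.$$
This contradicts (16) for large $n$.

So $q=o(\tau)$, and (1) gives $g=o(\tau)$. By (11) and (13),
$$\|Q-Q^*\|_F=o(\sqrt\tau).\tag{17}$$

### 7.3 Contraction

Now take $k=\lfloor\varepsilon r/4\rfloor$, and redefine $\Pi$, $a$ and $q$ accordingly. Then $p-k\ge(1+\varepsilon/2)r$. Proposition 9(2) gives $s_1+\dots+s_{p-k+1}\gtrsim1$. By (1), $q\le Kg$ for a constant $K\ge1$.

Since $g>0$, we may define
$$B=\frac{Y\Pi Y^\top}{nkKg}.$$
It satisfies $\|B\|\le1/k$, $\operatorname{tr}B\le1$ and $\langle S^*,B\rangle\le1/k$. Proposition 9(1) gives $\langle L,B\rangle\lesssim\tau$, so (7) applies to $B$.

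We test with the difference of factors, a device familiar from low-rank matrix recovery [8]. Put
$$E=(X^*)^{1/2}-X^{1/2},\qquad h_i=\|E_i\|^2\le4.$$
By (2), (17) and $\operatorname{rank}X^*\lesssim1/\tau$, we have $\bar h=o(1)$. Hence (7) gives
$$\sum_ia_ih_i=nkKg\,\langle h,B\rangle=o(nkg).$$

Apply Lemma 3 to $Z=EE^\top/n$. Since $\|SX^{1/2}\|_F=\|SY\|_F\le\zeta$, we have $\langle S+\zeta,Z\rangle=-g+O(\zeta)$. Also $\bar a\le kKg$ and $\sum_ia_iZ_{ii}^2=o(kg/n)$. Therefore
$$(k-1)\big(g-O(\zeta)\big)\le\big(5\sqrt{nkKg}+\zeta\big)\cdot o\big(\sqrt{kg/n}\big)=o(kg).$$
This is impossible when $g>n^4\zeta$. Every $\zeta$-critical point thus has $ng\le n^5\zeta$, which proves Theorem 1(b). $\blacksquare$
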